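\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\ER}{\mathsf{ER}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\tm}{\tilde{m}}
\newcommand{\hg}{\hat{g}}
\newcommand{\bnu}{\bar{\nu}}
\newcommand{\eps}{\epsilon}

\title{Ricci flow with surgery at a polynomial scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Perelman's construction of 3-dimensional Ricci flow with surgery, the canonical neighborhood scale and the surgery radius come from an induction on time that uses a compactness argument at every step and gives no rate. We prove that both can be taken to be fixed negative powers of the time, uniformly over all normalized initial manifolds. The main step is a gap theorem with no noncollapsing hypothesis: a 3-manifold with very negative entropy and almost nonnegative curvature cannot nearly solve the shrinking soliton equation in $L^2$, unless it is about to become round.

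It follows that Ricci flow with surgery can be simulated in elementary recursive time, as conjectured by Kuperberg.
\end{abstract}

\section{Introduction}

Our goal is to prove two theorems about Ricci flow, one geometric and one computational. We call a closed, oriented Riemannian 3-manifold \emph{normalized} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$.

\begin{theorem}\label{th:main}
There are universal constants $a,b,\kappa>0$ with the following property. Let $M$ be a normalized 3-manifold, let $T\ge2$, and let
\[ r=T^{-a}, \qquad 0<h\le T^{-b}. \]
Then the Ricci flow with cutoff at radius $h$ that starts at $M$ exists on $[0,T]$. It is $\kappa$-noncollapsed at scales up to $r$, and every point with scalar curvature at least $r^{-2}$ has a canonical neighborhood.
\end{theorem}

\begin{theorem}\label{th:er}
Ricci flow with surgery on a closed, oriented Riemannian 3-manifold can be simulated, up to any given time and to any given accuracy, by an elementary recursive algorithm.
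\end{theorem}

The terms in Theorem~\ref{th:main} are reviewed in Section~\ref{s:surgery}. With $h=T^{-b}$, the theorem says that the whole flow has polynomial geometry. Its curvature is at most $T^{O(1)}$, its injectivity radius is at least $T^{-O(1)}$, and it cuts at most $\Vol(M)\,T^{O(1)}$ necks. None of the exponents depend on the volume or the topology of $M$.

Theorem~\ref{th:er} is stated precisely in Section~\ref{s:er}. An algorithm is \emph{elementary recursive}, or in $\ER$, if its running time is at most a tower of exponentials of fixed height. Kuperberg \cite{Kuperberg} showed that the homeomorphism problem for closed, oriented 3-manifolds is in $\ER$, using the statement of geometrization but not its proof. He conjectured that Ricci flow with surgery can be simulated in $\ER$ as well \cite[Conj.~9.1]{Kuperberg}. The obstacle is not numerical analysis. It is that one had no bound on how small the features of the flow can be.

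The new ingredient in both theorems is Theorem~\ref{th:gap}. It implies that once Perelman's entropy is below a universal threshold, it drops by a definite amount each time that we double the scale and look backward in time. Up to time $T$ there is only $O(\log T)$ entropy to lose. So the flow can be badly collapsed on only $O(\log T)$ dyadic scales, and below those scales Perelman's compactness argument applies with universal constants.

\begin{remark}
Kuperberg paraphrases his conjecture as placing Perelman's proof in $\ER$. In Theorem~\ref{th:er} the time $T$ is part of the input. We do not bound the time at which the flow displays the geometric decomposition, and that stronger reading is left open (Conjecture~\ref{c:time}). Also, $a$ and $b$ come from a fixed number of compactness arguments, and we do not compute them.
\end{remark}

\subsection{History and discussion}

Perelman \cite[Sec.~5]{P2} constructs the flow on one dyadic time interval after another. The noncollapsing constant $\kappa$ for each interval depends on the previous canonical neighborhood scale $r$. The next $r$ is obtained from this $\kappa$ by contradiction. The later accounts that we know, such as \cite{KL,BBM}, are equally ineffective. Bamler \cite{Bamler} showed that a flow with sufficiently precise surgeries has only finitely many of them, but without a quantitative bound. As far as we know, no rate for $r$ was known before.

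Half of Perelman's induction has been made effective. Zhang \cite{Zhang} and Ye \cite{Ye} derive noncollapsing through surgeries from a logarithmic Sobolev inequality. Our Lemma~\ref{l:jump} follows Zhang's idea of using an Agmon estimate for the entropy minimizer; that idea is in turn modelled on the treatment of $-4\Delta+R$ in \cite{P2,KL}. However, the resulting $\kappa$ tends to $0$ with time, so one still faces the unknown dependence of $r$ on $\kappa$.

The closest precedent for the other half is Perelman's observation \cite[Sec.~1.5]{P2} that every noncollapsed ancient solution that he considers is either round or noncollapsed with a universal constant. That statement concerns limits, and the limits are taken with $\kappa$ fixed. Likewise, Bamler's theory of almost self-similar flows \cite{Bamler:structure} and the compactness theorem of Haslhofer and M\"uller \cite{HM} assume an entropy bound. Dong and Li \cite{DL} study noncollapsing of exact shrinking solitons with bounded curvature. In Theorem~\ref{th:gap} there is no entropy bound and no upper curvature bound, and the soliton equation holds only approximately.

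We handle this by dividing the volume form by the exponential of the entropy and then changing the metric conformally. The result has a universal Sobolev constant and a universal $L^2$ curvature bound. In dimension 3, that is enough for smoothing in the manner of Yang \cite{Yang}. We can then take limits of local covers, as Fukaya \cite{Fukaya} did for metrics and Lott \cite{Lott} did for Ricci flows. To analyze the limits, we adapt maximum principle arguments of Hamilton \cite{Hamilton}, Ivey \cite{Ivey}, and Munteanu and Wang \cite{MW}.

\section{Ricci flow with surgery}\label{s:surgery}

We use the version of Perelman's construction due to Bessi\`eres, Besson, and Maillot \cite{BBM}, in which surgery is triggered by a curvature threshold. We write $R$ for scalar curvature. The letters $C$ and $c$ denote universal positive constants that may change from line to line.

An \emph{$\eps$-neck} of radius $h$ is a region that, after scaling lengths by $1/h$, is $\eps$-close in $C^{[1/\eps]+1}$ to the cylinder $S^2\times(-1/\eps,1/\eps)$ with $R=1$. It is \emph{strong} if the flow is likewise close to the shrinking cylinder for the preceding time $h^2$. We fix a small $\eps$, small enough in particular that
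\begin{equation}\label{e:neck}
|\nabla R|\le R^{3/2}/8
\end{equation}
at the center of an $\eps$-neck.

A \emph{canonical neighborhood} of $x$ is a strong $\eps$-neck centered at $x$, or a cap consisting of a core that contains $x$ followed by an $\eps$-neck, or a closed component of positive curvature. It is required to satisfy the estimates in \cite[Sec.~1.5]{P2} and \cite[Sec.~4]{BBM}. We need only the following consequences. Its diameter is at most $CR(x)^{-1/2}$, the function $R$ varies on it by at most a factor of $C$, and $|\nabla R|\le CR^{3/2}$ at $x$. Unless it is a component $\eps$-close to constant curvature, the injectivity radius at $x$ is at least $cR(x)^{-1/2}$.

\emph{Surgery} on a family of disjoint $\delta$-necks cuts them along their middle spheres and attaches caps by the Hamilton--Perelman formula \cite[Sec.~3]{BBM}. This formula interpolates between the neck metric and a fixed cap, using a fixed cutoff function and conformal factor. The metric is unchanged outside of the caps. Each cap together with its half-neck is close to a rescaled standard cap. Some components may then be discarded. A \emph{Ricci flow with surgery} is a sequence of smooth Ricci flows joined by such operations. If it starts at a normalized manifold, then the Hamilton--Ivey estimate holds throughout. Thus for every $\eta>0$ there is a $\Lambda_\eta$ such that
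\begin{equation}\label{e:pinch}
R\ge-\frac{6}{1+4t}, \qquad \sec\ge-\eta R-\Lambda_\eta .
\end{equation}
In particular $|\Rm|\le C\max(R,1)$.

We call a component \emph{nearly round} if its sectional curvatures lie in $[K,2K]$ for some $K>0$. It is then a spherical space form \cite{Hamilton}. Given parameters $r,\delta,h,D$, let $\Theta=2Dh^{-2}$. A \emph{Ricci flow with cutoff} at radius $h$ obeys these rules:
\begin{enumerate}
\item When $\max R$ reaches $\Theta$, we perform surgery on disjoint strong $\delta$-necks of radius $h$. We discard some components on which $R\ge r^{-2}$, including at least one side of each neck. Afterward $\max R\le\Theta/2$.
\item We discard a component as soon as it is nearly round.
\end{enumerate}
By a \emph{surgery time} we mean a time when rule 1 applies. Since $|\Rm|\le C\Theta$, consecutive surgery times are at least $c/\Theta$ apart. Surgery does not increase volume, so by \eqref{e:pinch} the volume at time $t$ is at most $(1+4t)^{3/2}\Vol(M)$.

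A flow is \emph{$\kappa$-noncollapsed at scales up to $s$} if every ball of radius $\ell\le s$ on which $|\Rm|\le\ell^{-2}$ has volume at least $\kappa\ell^3$.

\begin{theorem}[Perelman {\cite[Secs.~4, 5.4]{P2}}, Bessi\`eres--Besson--Maillot {\cite[Thm.~5.1, Props.~A, B]{BBM}}]\label{th:perelman}
For every $\kappa>0$ there are $r_0,\delta_0\in(0,1)$, and for every $\delta\le\delta_0$ there are $h_0\in(0,\delta)$ and $D>10$, with the following property. Let $s\le1$, $r=r_0s$, and $h\le h_0r$. Suppose that a Ricci flow with cutoff starts at a normalized manifold, is defined on $[0,t_*]$, and is $\kappa$-noncollapsed at scales up to $s$. Then:
\begin{enumerate}
\item Every point with $R\ge r^{-2}$ has a canonical neighborhood.
\item If $\max R=\Theta$ at time $t_*$, then rule 1 can be carried out at that time.
\end{enumerate}
\end{theorem}

Our statement differs from that in \cite{BBM} in three conventions. First, the case $s<1$ is the case $s=1$ rescaled. Second, \cite{BBM} works with an arbitrary fixed pair $(h,D)$ that satisfies Theorem 5.1 there. Any smaller $h$ satisfies it too, with the same $D$, as one sees by decreasing $r$ and rescaling. Third, rule 2 is a form of Perelman's convention \cite[Sec.~4.4]{P2}, which \cite{BBM} does not impose. It does not affect the proof of part 1, which blows up at a first point without a canonical neighborhood and involves only the component of that point and its past.

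\section{Entropy and some notation}

Let $(N,g)$ be a closed, connected 3-manifold. For $\sigma>0$ and $\int w^2\,dV=1$, Perelman's entropy \cite{P1} is
\[ \cW(w,\sigma)=\int\left(\sigma(4|\nabla w|^2+Rw^2)-w^2\log w^2\right)dV-\tfrac32\log(4\pi\sigma)-3. \]
Let
\[ \mu(N,\sigma)=\inf_w\cW(w,\sigma), \qquad \nu(N,\tau)=\inf_{0<\sigma\le\tau}\mu(N,\sigma). \]
The function $\mu$ is continuous in $\sigma$ and tends to $0$ with $\sigma$. So if $\nu(N,\tau)<0$, then it is attained by a pair $(\phi,\sigma)$ with $\phi$ smooth and positive \cite[Sec.~3.1]{P1}, \cite{Rothaus}. We call this pair a \emph{minimizer}. With $\mu=\mu(N,\sigma)$, it satisfies
\begin{equation}\label{e:el}
\sigma(-4\Delta\phi+R\phi)=\left(\log\phi^2+\mu+3+\tfrac32\log(4\pi\sigma)\right)\phi.
\end{equation}
Write $\phi^2=(4\pi\sigma)^{-3/2}e^{-f}$. The \emph{defect} of the minimizer is the scale-invariant number
\[ \mathcal D=\sigma\left(\int\Big|\Ric+\nabla^2f-\frac{g}{2\sigma}\Big|^2\phi^2\,dV\right)^{1/2}. \]

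We use three standard facts \cite[Secs.~3, 4]{P1}, \cite{KL}.
\begin{enumerate}
\item[(E1)] Along a smooth Ricci flow, $\nu(N(t),\tau_0-t)$ is nondecreasing. At a time with a minimizer $(\phi,\sigma)$ of defect $\mathcal D$, its lower left derivative is at least $2\mathcal D^2/\sigma$. This is the monotonicity formula, applied to the conjugate heat flow that ends at $\phi^2$.
\item[(E2)] A ball of radius $\ell\le\sqrt\tau$ on which $|\Rm|\le\ell^{-2}$ has volume at least $ce^{\nu(N,\tau)}\ell^3$.
\item[(E3)] If $R\ge-6/\tau$, then $\nu(N,3\tau)\ge\nu(N,\tau)-14$. Indeed, $\cW(w,3\sigma)\ge\cW(w,\sigma)-12-\frac32\log3$ for $\sigma\le\tau$.
\end{enumerate}

In a flow with surgery, a component at time $t_0$ descends from a unique component $N(t)$ at each time $t\le t_0$. We call this family its \emph{lineage}.

\section{The surgery scale is polynomial}

\subsection{The outer proof}

We first deduce Theorem~\ref{th:main} from three supporting results. The main one is proved in Section~\ref{s:gap}.

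\begin{theorem}[Gap theorem]\label{th:gap}
There are universal constants $\eta>0$, $Y_0>0$, and $\theta\in(0,1/2]$ with the following property. Let $(N,g)$ be a closed, connected 3-manifold such that
\[ \nu(N,1)\le-Y_0, \qquad \sec\ge-\eta(R+1), \]
and suppose that $\nu(N,1)$ has a minimizer $(\phi,1)$ with defect at most $\eta$. Then the Ricci flow from $g$ is smooth on $[0,\theta]$, it satisfies $\int|\Rm|^2\,dV\le1$ there, and it is nearly round at time $\theta$.
\end{theorem}

The other two results concern a Ricci flow with cutoff, with normalized initial condition, at a time $t\le T$. We assume that $N$ is a component at time $t$ that is not nearly round, that its points with $R\ge r^{-2}$ have canonical neighborhoods, and that $\nu(N,1)\ge-L$ for some $L\ge0$. We let $\rho=e^{-L}r$ and assume that $h\le c\rho/T$. If $t$ is a surgery time, then $N_+$ denotes any component that comes from $N$ by that surgery.

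\begin{lemma}\label{l:small}
There is a universal $Y_1\ge1$ such that $\mu(N,\sigma)\ge-Y_1$ and $\mu(N_+,\sigma)\ge-Y_1$ for all $\sigma\le12\rho^2$. Also $\nu(M,1)\ge-Y_1$ for every connected, normalized $M$.
\end{lemma}

Let $\bnu=\min(\nu,-Y_1)$.

\begin{lemma}\label{l:jump}
If $\tau\le5T$, then $\bnu(N_+,\tau)\ge\bnu(N,\tau)-CT(h/\rho)^4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We begin with the universal constants. Let $Y=\max(Y_0,Y_1)$, and let $\kappa=ce^{-Y-1}$ with $c$ as in (E2). Take $r_0,\delta,h_0,D$ from Theorem~\ref{th:perelman} for this $\kappa$. Let $\tau_1=\min(1/2,\eta/\Lambda_\eta)$, where $\eta$ is from Theorem~\ref{th:gap}.

Next let
\[ L=Y_1+15+14\log_2(1+T). \]
Choose $a\ge1$ so that, for all $T\ge2$, the number $s=T^{-a}/r_0$ satisfies
\begin{equation}\label{e:s}
2\eta^2\log\frac{\tau_1}{2s^2}\ge L.
\end{equation}
Then $r=r_0s=T^{-a}$ and $\rho=e^{-L}r\ge T^{-C}$. There are at most $CTh^{-2}$ surgery times in $[0,T]$, so the error terms in Lemma~\ref{l:jump} add up to at most $CT^2h^2\rho^{-4}$. Choose $b$ so that $h\le T^{-b}$ makes this sum at most $1$, and also gives $h\le h_0r$ and $h\le c\rho/T$.

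We construct the flow by induction on the surgery times. Suppose that it is defined on $[0,t_*]$ with $t_*\le T$, and that it has canonical neighborhoods at scale $r$ up to and including the last surgery time before $t_*$, if there is one. Fix a component at a time $t_0\le t_*$, with lineage $N(t)$. By rule 2, $N(t)$ is not nearly round for $t<t_0$.

\emph{Step 1: A logarithmic bound.} We claim that
\begin{equation}\label{e:coarse}
\bnu(N(t),1+t)\ge-L \qquad (t\le t_0).
\end{equation}
Assume this at all surgery times before $t$. Then Lemma~\ref{l:jump} applies at those times, so (E1) holds for $\bnu$ on $[0,t]$ up to a total error of $1$. If $t'\le t''\le 2t'+1$, then $1+t''+(t''-t')\le3(1+t')$. By (E3) and \eqref{e:pinch}, the left side of \eqref{e:coarse} therefore loses at most $14$ from $t'$ to $t''$, apart from surgery errors. It starts at $-Y_1$, and at most $1+\log_2(1+T)$ such steps reach $t$. This proves \eqref{e:coarse}.

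\emph{Step 2: A universal bound.} We claim that
\begin{equation}\label{e:fine}
\nu(N(t_0),s^2)\ge-Y-1.
\end{equation}
Suppose not. Let $\tau(t)=s^2+t_0-t$ and $n(t)=\nu(N(t),\tau(t))$. By the approximate monotonicity in step 1, $n(t)<-Y$ for all $t\le t_0$. Since $\nu(N(0),1)\ge-Y$, we must have $\tau(0)>1$.

Consider any time $t$, other than a surgery time, with $2s^2<\tau(t)\le\tau_1$. Let $(\phi,\sigma)$ be a minimizer for $n(t)$. We show that its defect exceeds $\eta$. If it does not, then Theorem~\ref{th:gap} applies to $g(t)/\sigma$; the curvature hypothesis follows from \eqref{e:pinch} and $\sigma\le\tau_1$. So the smooth flow from $N(t)$ satisfies $\int|\Rm|^2\,dV\le\sigma^{-1/2}$ until time $t+\theta\sigma$, when it is nearly round. Note that $t+\theta\sigma<t_0$.

No surgery can cut the lineage during this period. If one did, then $t$ would precede a surgery time, so Lemma~\ref{l:small} would apply at time $t$ and give $\sigma>\rho^2>h^2$. But the first neck to be cut has $\int|\Rm|^2\,dV\ge1/h>\sigma^{-1/2}$. Thus the lineage follows the smooth flow and becomes nearly round before $t_0$, which is impossible.

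By (E1), $n'(t)\ge2\eta^2/\tau(t)$ for almost every such $t$. Hence, by \eqref{e:s}, $n$ increases by at least $L-1$ while $\tau$ decreases from $\tau_1$ to $2s^2$. On the other hand, $-L\le n<-Y\le-1$ on that interval. This contradiction proves \eqref{e:fine}.

\emph{Step 3: Continuation.} By \eqref{e:fine} and (E2), the flow on $[0,t_*]$ is $\kappa$-noncollapsed at scales up to $s$. Theorem~\ref{th:perelman} gives canonical neighborhoods at scale $r$ on all of $[0,t_*]$, and it supplies a surgery at $t_*$ if one is due. We then continue the flow until the next surgery time or until $T$. There are finitely many surgery times, so the induction reaches $T$.
\end{proof}

\subsection{Small scales}

\begin{proof}[Proof of Lemma~\ref{l:small}]
Let $\ell(x)=\max(R(x),\rho^{-2})^{-1/2}$. We claim that $\ell$ is $C$-Lipschitz, that $|\Rm|\le C\ell^{-2}$, and that the injectivity radius at $x$ is at least $c\ell(x)$.

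On $N$, the first two claims follow from the gradient estimate for $R$ and from \eqref{e:pinch}. The third is part of the canonical neighborhood property when $R(x)\ge r^{-2}$. When $R(x)<r^{-2}$, the gradient estimate gives $|\Rm|\le Cr^{-2}$ on $B(x,cr)$. This ball has volume at least $ce^{-L}r^3$ by (E2), so the injectivity radius at $x$ is at least $ce^{-L}r=c\rho$ by \cite{CGT}. The claims persist on $N_+$ because the caps are almost standard.

Now cover either manifold by balls $B(x_j,c\ell(x_j))$ with bounded overlap, and add their Sobolev inequalities. Since $\ell^{-2}\le R+7\rho^{-2}$, for $\int w^2\,dV=1$ we obtain
\[ \|w\|_6^2\le CQ, \qquad Q=\int(4|\nabla w|^2+Rw^2)\,dV+7\rho^{-2}. \]
By Jensen's inequality,
\[ \int w^2\log w^2\,dV\le\tfrac32\log\|w\|_6^2\le\sigma Q-\tfrac32\log\sigma+C. \]
Thus $\mu\ge-C-7\sigma\rho^{-2}$. For a normalized manifold, the same argument works with $\rho=\ell=1$.
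\end{proof}

\subsection{One surgery}

\begin{proof}[Proof of Lemma~\ref{l:jump}]
We may assume that $\mu:=\nu(N_+,\tau)<-Y_1$. Let $(\phi,\sigma)$ be a minimizer on $N_+$. Then $\sigma>12\rho^2$ by Lemma~\ref{l:small}. Let $K\subset N_+$ be the union of the new caps with adjacent collars of width $h$. We will show that $\phi$ has little mass on $K$, and then cut it off.

Let $\gamma=\mu+3+\frac32\log(4\pi\sigma)$. For a Lipschitz function $\psi$ and $w=\psi\phi$, equation \eqref{e:el} gives
\begin{equation}\label{e:ims}
\sigma\int(4|\nabla w|^2+Rw^2)=\int(\log\phi^2+\gamma)w^2+4\sigma\int|\nabla\psi|^2\phi^2.
\end{equation}
Suppose that $\int w^2=1$. Then $\int w^2\log\phi^2\le\int w^2\log w^2$ by Jensen's inequality. Moreover $\cW(w,\sigma/2)\ge\mu$, which says that
\[ \int w^2\log w^2+\gamma\le\frac\sigma2\int(4|\nabla w|^2+Rw^2)+\tfrac32\log2. \]
Combining these with \eqref{e:ims}, and using homogeneity, we get for every $\psi$ that
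\begin{equation}\label{e:agmon}
\int R\psi^2\phi^2\le\frac3\sigma\int\psi^2\phi^2+8\int|\nabla\psi|^2\phi^2.
\end{equation}

The case $\psi=1$ shows that $\Omega=\{R\le\rho^{-2}\}$ is non-empty. Let $d$ be the distance from $\Omega$ in the metric $\max(R,\rho^{-2})\,g$, and take $\psi=e^{d/8}$. Outside of $\Omega$ we have $3/\sigma\le R/4$ and $8|\nabla\psi|^2\le R\psi^2/8$. Since $R\ge-6$ and $\sigma\le5T$, inequality \eqref{e:agmon} yields
\begin{equation}\label{e:decay}
\int_{N_+\setminus\Omega}Re^{d/4}\phi^2\le\frac{CT}{\sigma}.
\end{equation}

We claim that $d\ge16\log(\rho/h)-C$ on $K$. A path from $\Omega$ to $K$ reaches the set $\{R\ge h^{-2}/2\}$ before it enters a new cap. So it is enough to bound the length $d_0$ of a shortest path in $N$ from $\{R\le\rho^{-2}\}$ to $\{R\ge h^{-2}/2\}$, in the same conformal metric. Every point $x$ on this path has a canonical neighborhood of conformal diameter at most $C$. Suppose that $x$ is farther than that from both ends. Then its neighborhood is not a closed component. It is not a cap either, since the path would cross the neck of the cap twice and could be shortened along a cross section. So $x$ is the center of an $\eps$-neck, and by \eqref{e:neck}, $\log R$ changes there at rate at most $1/8$. Near the ends it changes at rate at most $C$. Hence $2\log(\rho/h)\le d_0/8+C$, as claimed.

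Since $R\ge ch^{-2}$ on $K$, inequality \eqref{e:decay} now gives
\[ \frac{\sigma}{h^2}\int_K\phi^2\le CT(h/\rho)^4. \]
Choose $0\le\chi\le1$ that vanishes on the caps, equals $1$ outside of $K$, and has $|\nabla\chi|\le C/h$. Then $\chi\phi$ extends by zero to $N$, and $z=\int\chi^2\phi^2$ lies in $[1/2,1]$. By \eqref{e:ims},
\[ \cW(\chi\phi/\sqrt z,\sigma)=\mu+\log z+\frac1z\int\left(4\sigma|\nabla\chi|^2-\chi^2\log\chi^2\right)\phi^2\le\mu+CT(h/\rho)^4. \]
The left side is at least $\nu(N,\tau)$.
\end{proof}

\section{Proof of Theorem~\ref{th:gap}}\label{s:gap}

Let $(N,g)$ and $\phi$ be as in the theorem, with $\eta\le1/10$. The curvature hypothesis implies $R\ge-1$. Let $\mu=\nu(N,1)$, and define
\[ F=f-\mu, \qquad dm=e^{-\mu}\,dV, \qquad E=\Ric+\nabla^2F-\tfrac12g. \]
Then $\phi^2\,dV=(4\pi)^{-3/2}e^{-F}dm$ is a probability measure. We write $\langle\cdot\rangle$ for its integral and $\|\cdot\|$ for its $L^2$ norm, so that $\|E\|\le\eta$. The operator $\Delta_F=\Delta-\nabla F\cdot\nabla$ is symmetric for this measure. Equation \eqref{e:el} becomes
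\begin{equation}\label{e:elF}
2\Delta F-|\nabla F|^2+R+F=3.
\end{equation}
The point of what follows is that no constant depends on $\mu$.

\subsection{Integral estimates}

\begin{lemma}\label{l:integral}
Let $G=F-3/2$. Then $\min F\le2$ and
\[ \left\langle|\Rm|^2+|\nabla^2F|^2+|\nabla F|^4\right\rangle\le C, \qquad \|\Ric-\tfrac12g\|\le\|G\|+7\|E\|. \]
\end{lemma}

\begin{proof}
We have $\tr E=R+\Delta F-3/2$, so \eqref{e:elF} says that
\[ \Delta_FG=-G-\tr E. \]
Integrating gives $\langle G\rangle=-\langle\tr E\rangle$, and hence $\min F\le2$. Also
\[ \|\nabla F\|^2=\langle\Delta F\rangle=\tfrac32-\langle R\rangle+\langle\tr E\rangle\le3, \qquad \|G\|^2=\|\nabla F\|^2-\langle G\tr E\rangle, \]
so $\|G\|\le C$. Integration by parts gives
\[ \langle|\nabla F|^4\rangle=\left\langle|\nabla F|^2\Delta F+2\nabla^2F(\nabla F,\nabla F)\right\rangle\le4\left\langle|\nabla F|^2|\nabla^2F|\right\rangle, \]
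so $\langle|\nabla F|^4\rangle^{1/2}\le4\|\nabla^2F\|$. The weighted Bochner formula is
\[ \|\Delta_FF\|^2=\|\nabla^2F\|^2+\tfrac12\|\nabla F\|^2+\langle E(\nabla F,\nabla F)\rangle. \]
Therefore
\[ \|\nabla^2F\|^2\le(\|G\|+2\|E\|)^2+4\|E\|\,\|\nabla^2F\|, \]
which gives $\|\nabla^2F\|\le\|G\|+6\|E\|$. The lemma follows, because $\Ric-g/2=E-\nabla^2F$ and $|\Rm|\le C|\Ric|$ in dimension 3.
\end{proof}

\subsection{A conformal metric}

The weight in Lemma~\ref{l:integral} can be absorbed into the metric. Let
\[ \tg=e^{2F}g, \qquad d\tm=e^{-\mu}\,dV_{\tg}=e^{3F}dm. \]
For any covariant 2-tensor $S$,
\begin{equation}\label{e:weight}
|S|_{\tg}^2\,d\tm=|S|_g^2\,e^{-F}dm.
\end{equation}

\begin{lemma}\label{l:conformal}
With all norms taken in $\tg$ and $\tm$, we have $\int|\Rm_{\tg}|^2\,d\tm\le C$, and every function $w$ satisfies
\begin{equation}\label{e:sobolev}
\|w\|_6^2\le C\int(|\nabla w|^2+w^2)\,d\tm.
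\end{equation}
\end{lemma}

\begin{proof}
The Ricci tensor of $\tg$ is
\begin{equation}\label{e:confric}
\Ric-\nabla^2F+dF\otimes dF-(\Delta F+|\nabla F|^2)g.
\end{equation}
So the curvature bound follows from \eqref{e:weight} and Lemma~\ref{l:integral}.

When the inequalities $\mu(N,\sigma)\ge\mu$ for $\sigma\le1$ are written in terms of $m$, the number $\mu$ cancels. For $\int v^2\,dm=1$ they imply
\[ \int v^2\log v^2\,dm\le\sigma\int\left(4|\nabla v|^2+(R+3)v^2\right)dm-\tfrac32\log\sigma. \]
This also holds for $\sigma>1$, because the integral on the right is at least $2$. Such a family of logarithmic Sobolev inequalities implies a Sobolev inequality \cite[Cor.~2.2.8, Thm.~2.4.2]{Davies}, namely
\[ \Big(\int v^6\,dm\Big)^{1/3}\le C\int\left(8|\nabla v|^2+(R+3)v^2\right)dm. \]
We enlarged $4$ to $8$ in order to use the conformal covariance of $-8\Delta+R$. Setting $v=e^{F/2}w$, we obtain
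\[ \|w\|_6^2\le C\int(8|\nabla w|_{\tg}^2+Pw^2)\,d\tm, \qquad P=R_{\tg}+3e^{-2F}. \]
Since $\int e^{-4F}d\tm=(4\pi)^{3/2}$, we have $\|P\|_2\le C$. Finally
\begin{equation}\label{e:absorb}
\int|P|w^2\,d\tm\le\|P\|_2\|w\|_2^{1/2}\|w\|_6^{3/2},
\end{equation}
and Young's inequality gives \eqref{e:sobolev}.
\end{proof}

The next lemma is a case of Yang's smoothing argument \cite{Yang}. We include the proof to confirm that it allows any constant multiple of the volume form.

\begin{lemma}\label{l:smooth}
Suppose that a closed 3-manifold $(N,g_0)$ satisfies the conclusions of Lemma~\ref{l:conformal} with constant $A$, for some constant multiple of its volume form. Then there are $\theta\le1/2$ and $A'$, depending only on $A$, such that the Ricci flow $g_t$ exists on $[0,\theta]$ and satisfies
\[ \tfrac12g_0\le g_t\le2g_0, \qquad \|\Rm\|_2^2\le2A, \qquad |\Rm|\le A't^{-3/4}. \]
Moreover, if $w\ge0$ and $(\partial_t-\Delta)w\le C(|\Rm|+1)w$, then $w\le A't^{-3/4}\|w(0)\|_2$.
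\end{lemma}

\begin{proof}
Consider the maximal subinterval of $[0,1/2]$, starting at $0$, on which the first two bounds hold. The Sobolev inequality is uniform there. For $w$ as in the statement and $p\ge2$, inequality \eqref{e:absorb} with $P=|\Rm|$ gives
\[ \frac d{dt}\int w^p+\int|\nabla w^{p/2}|^2\le A''p^4\int w^p, \]
where $A''$ depends only on $A$. The case $p=2$ gives $\|w(t)\|_2\le e^{8A''t}\|w(0)\|_2$, and Moser iteration gives the pointwise bound. Both apply to $w=|\Rm|$. Since $t^{-3/4}$ is integrable, neither of the first two bounds can become an equality, nor can the flow become singular, before a time $\theta(A)$.
\end{proof}

\subsection{Local covers}

Apply Lemma~\ref{l:smooth} to $\tg$, and let $\hg$ be the metric at the final time. It is uniformly bi-Lipschitz to $\tg$. Its curvature is bounded, and so are the derivatives of its curvature by Shi's estimates. So there is a universal $\ell>0$ such that, for every $p$, the exponential map $\pi$ of $\hg$ is a local diffeomorphism with bounded distortion on the ball of radius $3\ell$ in $T_pN$. Let $B$ be the concentric ball of radius $\ell$.

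By \eqref{e:sobolev}, each $\hg$-ball of radius $\ell$ has $\tm$-measure at least $c$, that is, volume at least $ce^\mu$. Suppose that $q$ has $j$ preimages in $B$. By lifting geodesics from $q$, every point within distance $\ell$ of $q$ has at least $j$ preimages in $2B$. Hence $j\le Ce^{-\mu}$, and so
\begin{equation}\label{e:lift}
\int_B(H\circ\pi)\,dx\le C\int_NH\,d\tm \qquad (H\ge0).
\end{equation}

Pull everything back to $B$. By \eqref{e:weight} and \eqref{e:lift}, the curvature of $\tg$ and the $\tg$-Hessian of $F$ are bounded in $L^2(B)$, the gradient of $F$ is bounded in $L^4(B)$, and $\|E\|_{L^2(B)}\le C\eta$. By Morrey's inequality, $F$ has bounded oscillation on $B$. Using $\int e^{-4F}d\tm=(4\pi)^{3/2}$ again, we get
\begin{equation}\label{e:collapse}
F\ge-C, \qquad \Vol_{\hg}\,\pi(B)\le Ce^{4F(p)+\mu}.
\end{equation}
On $B$ the metric $\tg$ is uniformly bi-Lipschitz to a Euclidean metric, and its curvature is bounded in $L^2$, where $2>3/2$. So it has harmonic coordinates with uniform $W^{2,2}$ bounds on a ball of universal radius around the origin \cite{Anderson,Petersen}.

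Now take a sequence of such manifolds $N_i$ with $\eta_i\to0$ and $\mu_i\to-\infty$. It suffices to prove the conclusion of Theorem~\ref{th:gap} for all large $i$, with a universal $\theta$.

Given a subsequence and points $p_i$ with $F_i(p_i)$ bounded, we can pass to a further subsequence along which $\tg_i$ and $F_i$ converge in these coordinates, uniformly and weakly in $W^{2,2}$. Then so does $g_i=e^{-2F_i}\tg_i$. We call the limit $(g,F,p)$ a \emph{limit chart}, where $p$ is the origin. Let $\cG$ be the set of all limit charts.

\begin{lemma}\label{l:charts}
The set $\cG$ is non-empty and has these properties:
\begin{enumerate}
\item Each chart is smooth and satisfies
\[ \Ric+\nabla^2F=\tfrac12g, \qquad R+|\nabla F|^2=F, \qquad \sec\ge0. \]
\item Every point in a chart is the base point of another chart that agrees with it near that point. A sequence of charts with $F(p)$ bounded has a subsequence that converges smoothly to a chart.
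\item Each chart has a nilpotent Lie algebra $\mathfrak h$ of Killing fields that preserve $F$ and do not all vanish at $p$. The algebras can be chosen to agree when the base point is moved as in part 2.
\end{enumerate}
\end{lemma}

\begin{proof}
The set is non-empty because $-C\le\min F_i\le2$.

For part 1, curvature converges weakly in $L^2$. So the limit satisfies $E=0$, $\sec\ge0$, and \eqref{e:elF} almost everywhere. Together these give $R+|\nabla F|^2=F$ and
\[ \Delta_{\tg}F=2|\nabla F|^2_{\tg}+e^{-2F}(\tfrac32-F). \]
Since $\tg$ is H\"older and $\nabla F\in L^6$, elliptic estimates give $F\in C^{2,\alpha}$. The Ricci tensor \eqref{e:confric} of $\tg$ is then H\"older, so $\tg\in C^{2,\alpha}$ in harmonic coordinates. Alternating these two steps proves smoothness, with interior estimates that depend only on a bound for $F(p)$.

Part 2 follows by moving the points $p_i$, and from the interior estimates with a diagonal argument.

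For part 3, let $\Gamma_i$ be the pseudogroup of local deck transformations of $\pi_i$. It acts freely, and it preserves $\hg_i$, $\tg_i$, and $F_i$. By Fukaya \cite{Fukaya}, a subsequence converges to a closed pseudogroup whose identity component is a Lie group germ with nilpotent Lie algebra $\mathfrak h$. The limit preserves $F$ and the distance function of $\tg$, so it acts by smooth isometries of $g$. By \eqref{e:collapse}, the injectivity radius of $\hg_i$ at $p_i$ tends to $0$. If the limit orbit of $p$ were discrete, then for large $i$ the elements of $\Gamma_i$ that barely move the origin would form a non-trivial finite group. It would fix the center of mass of an orbit, contrary to freeness. So some field in $\mathfrak h$ is non-zero at $p$. Overlapping charts along the same subsequence have the same small deck transformations, and hence the same $\mathfrak h$.
\end{proof}

\subsection{Collapsed solitons}

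We do not need to assemble the charts into a space. We regard a scalar invariant such as $R$ or $F$ as a function on $\cG$, by evaluating it at the base point. By part 2 of Lemma~\ref{l:charts}, a continuous invariant that tends to $+\infty$ with $F$ attains a minimum on $\cG$, and this is a local minimum in the minimizing chart. So we can use the maximum principle.

\begin{lemma}\label{l:round}
In every limit chart, $F=3/2$.
\end{lemma}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of $\Ric$. The condition $\sec\ge0$ says that $\lambda_3\le R/2$, and it implies $\lambda_1\ge0$. We use the standard soliton identities
\begin{gather*}
\nabla R=2\Ric(\nabla F), \qquad \Delta_FF=\tfrac32-F, \\
\Delta_FR=R-2|\Ric|^2, \qquad \Delta_F\Ric=\Ric-Q.
\end{gather*}
Here $Q$ is diagonal in an eigenbasis of $\Ric$, with entries $Q_i=\lambda_i(\lambda_j+\lambda_k)+(\lambda_j-\lambda_k)^2$ for $\{i,j,k\}=\{1,2,3\}$. In particular, in the barrier sense,
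\begin{equation}\label{e:lambda}
\Delta_F\lambda_1\le\lambda_1-Q_1\le\lambda_1(1-R+\lambda_1).
\end{equation}
By the strong maximum principle, if $\lambda_1$ vanishes at a point, then it vanishes on the whole chart. In that case $\lambda_2=\lambda_3=R/2$.

Collapse enters through the following observation. Let $p$ be a critical point of $F$, and take $X\in\mathfrak h$ with $X(p)\ne0$. Differentiating $XF=0$ shows that $X(p)$ is in the kernel of $\nabla^2F$. Thus
\begin{equation}\label{e:critical}
\text{at a critical point of $F$, $\ \tfrac12$ is an eigenvalue of $\Ric$ and $F=R\ge1$.}
\end{equation}
Let $F_0=\min_{\cG}F$, so that $F_0\ge1$. For $\beta>0$, at a minimum of $R+\beta F$ we have $(2\Ric+\beta)\nabla F=0$. So $\nabla F=0$ and $R=F\ge F_0$ there. Letting $\beta\to0$, we conclude that $R\ge F_0$ on all of $\cG$.

\emph{Case 1: $F_0=1$.} At a minimum $p$ of $F$, we have $R=1$ and $\lambda_3=1/2=\lambda_1+\lambda_2$. The nonnegative tensor $Rg/2-\Ric$ vanishes on the third eigenvector at $p$, so
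\[ 0\le(\Delta_F(Rg/2-\Ric))_{33}=Q_3-|\Ric|^2=-2\lambda_1\lambda_2. \]
Hence $\lambda_1=0$ at $p$, and so on the whole chart. Then $\Delta_FR=R-R^2\le0$, and $R$ has its minimum at $p$, so $R=1$ on the chart. Now $Q=\Ric$, and $0=\Delta_F|\Ric|^2=2|\nabla\Ric|^2$. Thus the chart is part of a round cylinder $S^2\times\R$, with $F=1+z^2/4$ and with $p$ on the sphere $z=0$.

The Killing fields that preserve $F$ form $\mathfrak{so}(3)$. A non-zero nilpotent subalgebra of it is spanned by one rotation $X$. Move the base point along the sphere toward a pole of $X$. Each new base point is again a minimum of $F$, so its chart is again cylindrical. The charts have a uniform size, so we reach the pole in finitely many steps. There $\mathfrak h$ vanishes at the base point, contrary to Lemma~\ref{l:charts}. So this case does not occur.

\emph{Case 2: $F_0>1$.} First, $\lambda_1>0$ on $\cG$. Otherwise, minimize $F$ among the charts with $\lambda_1=0$. The result is a critical point with eigenvalues $0,R/2,R/2$, so $R=1$ there by \eqref{e:critical}. This contradicts $R\ge F_0$.

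Second, $\lambda_1$ has a positive lower bound. At a minimum of $\lambda_1+\beta F$, inequality \eqref{e:lambda} gives
\[ 0\le\lambda_1(1-F_0+\lambda_1)+\beta(\tfrac32-F). \]
So either $\lambda_1\ge F_0-1$ or $F\le3/2$ there. By compactness, in both cases $\lambda_1\ge\lambda$ there, for some $\lambda\in(0,1)$ that does not depend on $\beta$. Letting $\beta\to0$ gives $\lambda_1\ge\lambda$ on $\cG$.

Third, $F$ is bounded. At a minimum of $R-\lambda F+\beta F^2$ we have $(2\Ric-\lambda+2\beta F)\nabla F=0$. So $\nabla F=0$ and $R=F$ there, and the minimum is positive. Letting $\beta\to0$ gives $R\ge\lambda F$. Next, for $\beta\le1$, at a minimum of $\log R-2\log F+\beta F$ we have
\[ 0\le\Delta_F(\log R-2\log F+\beta F)\le(1-\tfrac23R)+2+\tfrac32, \]
using $|\Ric|^2\ge R^2/3$ and $|\nabla F|^2\le F$. So $R\le7$ and $F\le7/\lambda$ there, and the minimum is at least $-2\log(7/\lambda)$. Letting $\beta\to0$ gives $R\ge(\lambda F/7)^2$ on $\cG$. Since $R\le F$, it follows that $F$ is bounded.

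Finally, $\lambda_1/R$ now attains a minimum $y\le1/3$. At that point,
\[ 0\le\Delta_F(\lambda_1-yR)\le2y|\Ric|^2-Q_1=-(1-3y)\lambda_1^2-(1-y)(\lambda_2-\lambda_3)^2. \]
Hence $y=1/3$, and every chart is Einstein. Then $R$ is constant on each chart, so $\Ric(\nabla F)=0$ and $\nabla F=0$. Thus $\Ric=g/2$ and $F=R=3/2$.
\end{proof}

\subsection{End of the proof}

We have $F_i\to3/2$ uniformly on $N_i$. Otherwise, since $N_i$ is connected and $-C\le\min F_i\le2$, we could choose points $p_i$ at which $F_i$ is bounded and stays away from $3/2$ along a subsequence. That would contradict Lemma~\ref{l:round}.

For large $i$, the metric $g_i$ is therefore uniformly bi-Lipschitz to $\tg_i$, and the measures $m_i$, $\tm_i$, and $\phi_i^2\,dV$ are uniformly comparable. So Lemma~\ref{l:smooth} applies to $g_i$ and $m_i$ with a universal $A$. We take $\theta$ from this application. On $[0,\theta]$,
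\[ \int|\Rm|^2\,dV\le2Ae^{\mu_i}\to0. \]
By Lemma~\ref{l:integral}, $\Ric-g_i/2\to0$ in $L^2(m_i)$. Along the flow, let
\[ Z=\Ric-\frac{g}{2(1-t)}. \]
In an evolving orthonormal frame, $(\partial_t-\Delta)\Ric=Q$ with $Q$ as above, and the second term of $Z$ solves the same equation. Since $Q$ is quadratic, $(\partial_t-\Delta)|Z|\le C(|\Rm|+1)|Z|$. By Lemma~\ref{l:smooth}, $Z\to0$ uniformly at time $\theta$. So for large $i$, the flow from $g_i$ is nearly round at time $\theta$. \qed

\section{Ricci flow is in $\ER$}\label{s:er}

\subsection{Statement of the simulation theorem}

A \emph{Nash manifold} here is a compact, smooth, semialgebraic submanifold of some $\R^n$, described by a formula with rational coefficients. A \emph{polynomial metric} on it is the restriction of a symmetric tensor with rational polynomial entries. Every closed Riemannian manifold can be approximated in this form \cite{Nash}. Integers in the input are written in binary.

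\begin{theorem}\label{th:precise}
There is an algorithm in $\ER$ with the following behavior. Its input is an oriented Nash 3-manifold $M$ with a polynomial metric $g$, and positive integers $T$ and $q$. Its output consists of rational times $0=t_0\le\dots\le t_J=T$, Nash manifolds $N_j$, and metrics $k_j(t)$ on $N_j$ for $t\in[t_j,t_{j+1}]$ that are polynomial in space and time. There is an exact Ricci flow with surgery that starts at $(M,g)$, with surgeries at the times $t_j$, such that:
\begin{enumerate}
\item Its slice at time $t\in[t_j,t_{j+1}]$ is isometric to a metric on $N_j$ that is within $1/q$ of $k_j(t)$ in the $C^2$ norm of $k_j(t)$.
\item Its surgeries are on $2\delta$-necks of radius at most $1/q$.
\item Each discarded component either has $R\ge q^2$, or has sectional curvatures in $[K,4K]$ for some $K>0$.
\end{enumerate}
The algorithm also lists the necks and the discarded components.
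\end{theorem}

Here $\delta$ is the constant in the proof of Theorem~\ref{th:main}, which we may fix as small as we like. The tolerances are looser than those in Section~\ref{s:surgery}, because an approximate calculation cannot test equalities such as $\max R=\Theta$. We assume that the fixed functions in the capping formula are computable in $\ER$, as the usual explicit choices are. The algorithm has finitely many universal constants built into it.

\subsection{Proof of Theorem~\ref{th:precise}}

We will search for a finite description of an approximate flow. Theorem~\ref{th:main} guarantees that a short one exists. As in \cite{Kuperberg}, the computational tool is that first-order statements about real polynomials can be decided in $\ER$ \cite{Collins}. We say that a number is \emph{elementary} if it is bounded by a fixed $\ER$ function of the input length.

Quantifier elimination gives elementary bounds for the extrinsic geometry of $M$, and for $g$, its inverse, and any fixed number of its derivatives. So $M$ has elementary volume, and it becomes normalized after scaling up by an elementary factor. We scale $T$ accordingly. We apply Theorem~\ref{th:main} with final time $\max(T,2q)$ and with the largest $h$ that it allows. Then $h<r\le1/(2q)$, and $1/h$ is elementary.

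Let $m=[2/(3\delta)]$. A \emph{transcript} with bounds $(\Lambda,\zeta)$ consists of data $t_j,N_j,k_j(t)$ as in the theorem, with $N_0=M$ and $J\le\Lambda$. For each $0<j<J$, it also includes Nash parametrizations of disjoint necks in $N_{j-1}$, a choice of components to discard, and a semialgebraic $C^{m+3}$ diffeomorphism $\Phi_j$ from the surgered manifold to $N_j$. It must satisfy these conditions:
\begin{enumerate}
\item Each $N_j$ has a tubular neighborhood of radius $1/\Lambda$. Its second fundamental form, the metrics $k_j(t)$, the maps, and the inverses of the metrics and maps are bounded by $\Lambda$ in $C^{m+3}$.
\item The tensors $k_0(0)-g$ and $\partial_tk_j+2\Ric(k_j)$ have $C^{m+1}$ norm at most $\zeta$.
\item The necks are $(3\delta/2)$-necks with radii in $[2h/3,3h/2]$. Each discarded component has $R\ge2r^{-2}/3$, or has sectional curvatures in some interval $[K,3K]$ with $K>0$.
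\item The metric $\Phi_j^*k_j(t_j)$ is within $\zeta$ in $C^{m+1}$ of the result of applying the capping formula to $k_{j-1}(t_j)$.
\end{enumerate}

\begin{lemma}\label{l:shadow}
If $\Lambda$ is elementary, then there is a $\zeta>0$, with $1/\zeta$ elementary, such that every transcript with bounds $(\Lambda,\zeta)$ satisfies the conclusions of Theorem~\ref{th:precise}.
\end{lemma}

\begin{proof}
Suppose that the exact flow has been constructed through the surgery at time $t_j$, and that its metric has been transferred to $N_j$ within distance $e_j$ of $k_j(t_j)$ in $C^{m,1/2}$. Evolve it by the Ricci--DeTurck flow with background metric $k_j(t)$. This is the Ricci flow up to diffeomorphisms. Its difference from $k_j(t)$ solves a quasilinear, strictly parabolic system whose coefficients are controlled by $\Lambda$ and whose source term is at most $\zeta$.

By the Schauder estimates, applied on successive time intervals of length $\Lambda^{-C}$, there is an elementary $A$ with the following property. If $e_j+\zeta\le1/A$, then the solution exists until $t_{j+1}$ and stays within $A(e_j+\zeta)$ of $k_j(t)$ in $C^{m,1/2}$.

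Now perform exact surgery on the listed necks and transfer the result by $\Phi_{j+1}$. For a fixed neck parametrization, the capping formula is Lipschitz in the metric in $C^{m,1/2}$. After enlarging $A$, we get $e_{j+1}\le A(e_j+\zeta)$. So all errors are at most $(2A)^{\Lambda+1}\zeta$. An elementary value of $1/\zeta$ makes them small enough to justify the induction and to give conclusions 1--3.
\end{proof}

\begin{lemma}\label{l:exists}
There is an elementary $\Lambda$ such that, whenever $1/\zeta$ is elementary, there is a transcript with bounds $(\Lambda,\zeta)$ of elementary length.
\end{lemma}

\begin{proof}
Take the flow given by Theorem~\ref{th:main}. Its curvature, inverse injectivity radius, volume, number of necks, and number of components are elementary. So are the derivatives of its curvature up to order $[1/\delta]-2$, by the bounds for the initial metric and the caps, together with Shi's estimates. If $\delta$ is small, this order exceeds $m+20$, which covers the derivatives lost below.

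Embed the manifold of each smooth stage in a Euclidean space, using cut-off normal coordinates centered at the points of a net. For the first stage, keep the given embedding of $M$. The dimension, the inverse radius of a tubular neighborhood, and the $C^{m+10}$ bounds of this embedding are elementary.

We make it a Nash manifold by Nash's construction \cite{Nash}. In the tubular neighborhood, let $v(x)$ be the displacement from the nearest point of the manifold, and let $P(x)$ be the normal projection at that point. Approximate $v$ by a polynomial $v'$. Approximate $P$ by a symmetric polynomial matrix, and let $P'$ be its spectral projection for the eigenvalues near $1$. Inside a semialgebraic neighborhood of the manifold, the equation $P'v'=0$ defines a Nash manifold that is $C^{m+6}$-close to the original one.

Next, transfer the metrics, necks, and gluing maps to these Nash manifolds, extend them to the ambient spaces, and approximate them by rational polynomials. For a map, follow the polynomial by nearest-point projection to the target. For $\Phi_j$, first patch the approximations on the caps and on the rest of the manifold with a piecewise polynomial $C^{m+3}$ cutoff function. Round the surgery times to rationals, reparametrizing time slightly. Discard each nearly round component at a rational time no later than, and very close to, the original time.

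Every function that we approximated has an elementary bound on one more derivative than conditions 1--4 require. Bernstein polynomials of elementary degree and height therefore achieve any elementary accuracy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:precise}]
Take $\Lambda$ from Lemma~\ref{l:exists} and $\zeta$ from Lemma~\ref{l:shadow}. Replace the fixed functions in the capping formula by piecewise polynomials, accurately enough to change the quantity in condition 4 by at most $\zeta/4$. With that replacement, the assertion that a given string encodes a transcript with bounds $(\Lambda,\zeta/2)$ is a first-order statement about real polynomials.

Test all strings in order of length, and output the first one that passes. By Lemma~\ref{l:exists}, applied with $\zeta/4$, the search ends at an elementary length, so it is in $\ER$. The output is a transcript with bounds $(\Lambda,\zeta)$, so it is correct by Lemma~\ref{l:shadow}. This also proves Theorem~\ref{th:er}.
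\end{proof}

\section{Open problems}

The following statement would upgrade Theorem~\ref{th:er} to an elementary version of Perelman's entire proof.

\begin{conjecture}\label{c:time}
There is a time, bounded by an elementary function of the volume of the normalized initial manifold, at which each component of the flow consists of almost hyperbolic pieces with incompressible cusps, together with graph manifolds.
\end{conjecture}

The difficulty is that the flow may form an almost hyperbolic piece with a compressible cusp. Such a piece eventually collapses, but one must bound how long it lasts, and this can happen many times.

We also do not know the least possible exponent $a$ in Theorem~\ref{th:main}. A proof of Theorem~\ref{th:gap} by integral identities alone would give an explicit exponent for large $T$. The present proof uses the dimension twice, once to classify the limit solitons and once because an $L^2$ curvature bound is subcritical. In dimension 4 that bound is critical, and it would be interesting to know whether some gap theorem survives.

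Finally, the exhaustive search in Section~\ref{s:er} is wasteful. Since the geometry is polynomial, a direct numerical method should do much better.

\end{document}
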